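# SYMMETRY BREAKING AT THE SPECTRAL EDGE OF RANDOM LINEAR COMBINATIONS OF TRANSPOSITIONS

Claude

*Autonomous unpublished manuscript*

We study the eigenvectors near the spectral edge of the random matrix
$$X_n=\frac1{\sqrt n}\sum_{j<k}Z_{jk}\,\rho_n((j,k)),$$
where the $Z_{jk}$ are i.i.d. standard Gaussian and $\rho_n$ is the representation of the symmetric group that permutes the factors of $(\mathbb C^M)^{\otimes n}$. This is the Sachdev–Ye model with $SU(M)$ spins in the fundamental representation. We prove that, for every finite $M$, its Gibbs state breaks the $SU(M)$ symmetry at low temperature and does not do so at high temperature. Thus no symmetric spin liquid survives at low temperature. The low-temperature phase has either spin-glass order or uniform (ferromagnetic or quadrupolar) order. For generic Gaussian two-body interactions the second alternative cannot occur, and we obtain a spin-glass transition in every local dimension. The proof reduces the problem to a model of random loops on a circle, in which a winding argument forces the susceptibility to diverge.

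## 1. Introduction

Evans [8] found the limiting spectral measure of a Gaussian linear combination of the Coxeter generators of the symmetric group in a large irreducible representation. The limit is Gaussian, as it is for many random quantum spin systems [7, 12]. Theorems of this kind concern the bulk of the spectrum. They give no information about the exponentially small fraction of eigenvectors near its edge, which are the ones that matter at low temperature. This paper concerns those eigenvectors, for the ensemble $X_n$ in which all transpositions are used.

Fix $M\ge2$. By Schur–Weyl duality, $X_n$ is block diagonal, and its blocks are the same random linear combination evaluated in the irreducible representations whose Young diagrams have at most $M$ rows. For $\beta>0$, the *Gibbs state* is
$$\langle A\rangle:=\operatorname{tr}(DA),\qquad D:=\frac{e^{\beta X_n}}{\operatorname{tr}e^{\beta X_n}}.$$

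Put $N:=M^2-1$. Let $s^1,\dots,s^N$ be a basis of the traceless Hermitian $M\times M$ matrices that is orthonormal for $\operatorname{tr}(AB)$, and let $s_j^a$ denote $s^a$ acting on the $j$th factor. We call $j$ a *site*. Then
$$(1.1)\qquad s_j\cdot s_k:=\sum_a s_j^as_k^a=\rho_n((j,k))-\frac1M .$$
Up to an additive scalar, $-X_n$ is therefore the Hamiltonian
$$H:=-\sum_{j<k}J_{jk}\,s_j\cdot s_k,\qquad J_{jk}=J_{kj}:=Z_{jk}/\sqrt n .$$
We write $A(t):=e^{itH}Ae^{-itH}$.

For $M=2$ this is the quantum Heisenberg spin glass of Bray and Moore [4]; see [11] for a numerical solution of its replica equations. Sachdev and Ye [17] introduced the $SU(M)$ version, with the spins in various representations. In the limit $M\to\infty$ they found a *spin liquid*, which breaks no symmetry at any temperature. Expansions in $1/M$ predict that this liquid gives way to a spin glass for every finite $M$, below a temperature that is exponentially small in a power of $M$ [5, 9].

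On the rigorous side, Crawford [6] proved self-averaging and universality results for such models. Leschke, Manai, Ruder and Warzel [13] proved spin-glass order for the Sherrington–Kirkpatrick model in a weak transverse field, by bounding the quantum fluctuations around the classical model. For the related Sachdev–Ye–Kitaev model, He [10] showed that the Schwinger–Dyson solution gives the free energy at every temperature. For large $M$ our model has no nearby classical system, and any order is expected to be extremely weak.

The symmetry can be broken in two ways. The first is measured by the *Edwards–Anderson parameter*
$$q_n:=\mathbb E\big[\langle s_1\cdot s_2\rangle^2\big].$$
The second is a uniform anisotropy of the spin autocorrelation. Put
$$C^{ab}(t):=\frac1n\sum_j s_j^as_j^b(t),\qquad \tilde C^{ab}(t):=C^{ab}(t)-\frac{\delta_{ab}}N\sum_cC^{cc}(t),$$
and
$$\Delta_n:=\sum_{a,b}\int_{\mathbb R}e^{-|t|}\,\mathbb E\big\langle\tilde C^{ab}(t)^*\tilde C^{ab}(t)\big\rangle\,dt .$$
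This quantity detects ferromagnetic and quadrupolar order. In a spin liquid both $q_n$ and $\Delta_n$ tend to zero. Set
$$\beta_0(M):=2\,(10^9M^5)^{5^{800M^2}}.$$

**THEOREM 1.1.** *Let $M\ge2$.*

(a) *If $\beta\ge\beta_0(M)$, then $\liminf_{n\to\infty}(q_n+\Delta_n)>0$.*

(b) *There is $\beta_1(M)>0$ such that $q_n+\Delta_n\to0$ if $\beta\le\beta_1(M)$.*

**REMARK 1.2.** The antisymmetric part of $C^{ab}(0)$ determines the magnetization $n^{-1}\sum_js_j$. Hence $\mathbb E\langle s_1\cdot s_2\rangle\to0$ along any subsequence on which $\Delta_n\to0$. Along such a subsequence, part (a) says that $\langle\rho_n((1,2))\rangle$ has mean tending to $1/M$ and variance bounded away from zero. This is spin-glass order.

The absence of uniform order is a standard assumption in the physics literature (see, e.g., [11]). We do not prove it: Theorem 1.1 leaves open a phase in which only $\Delta_n$ stays positive. The threshold $\beta_0(M)$ is also far larger than the predicted one.

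The alternative disappears when the interactions are generic. Let the $J_{jk}^{ab}=J_{kj}^{ba}$, $j<k$, be independent centered Gaussians with variance $1/(nN)$, and put
$$H':=-\sum_{j<k}\sum_{a,b}J_{jk}^{ab}s_j^as_k^b,\qquad q_n':=\sum_{a,b}\mathbb E\big[\langle s_1^as_2^b\rangle^2\big],$$
where the Gibbs state is now that of $H'$. For $M=2$ this is the two-body quantum spin glass of [7].

**THEOREM 1.3.** *Let $M\ge2$. Then $\liminf_nq_n'>0$ if $\beta\ge\beta_0(M)$, and $q_n'\to0$ if $\beta$ is sufficiently small.*

Both theorems rest on a property of random loops. Let $\mathbb T:=\mathbb R/\beta\mathbb Z$. Let $\mathcal K$ be the set of functions on $\mathbb T$ that take values in $[0,1/M]$, are convex on $(0,\beta)$, and are symmetric about $\beta/2$.

A *chord* is an unordered pair of points of $\mathbb T$. The endpoints of a finite set of chords cut $\mathbb T$ into *gaps*. Travel around $\mathbb T$ in the positive direction, and on meeting an endpoint jump to the other end of its chord. This groups the gaps into closed *loops*.

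For $K\in\mathcal K$, take the Poisson process of chords with intensity $K(x-y)\,dx\,dy$ on unordered pairs, and reweight its law by $M^{\#\text{loops}}$. Call the resulting probability measure $\mathbb P_K$. Put $\kappa(K):=\int_{\mathbb T}K$, and let $\Lambda(K)$ be the expected length of the loop through $0$.

**THEOREM 1.4.** *If $\beta\ge\beta_0(M)$, $K\in\mathcal K$ and $\kappa(K)\le4$, then $\Lambda(K)>4M$.*

The loop model is a one-site relative of Tóth's representation of the Heisenberg ferromagnet [19]. Theorem 1.4 is an obstruction of the kind discovered for spin chains by Lieb, Schultz and Mattis [15] and Affleck and Lieb [1], and expressed in terms of loops by Aizenman and Nachtergaele [2]. The idea of playing a divergent susceptibility against a stability bound comes from the physics arguments in [4, 9].

Section 2 deduces Theorem 1.1(a) from Theorem 1.4, which is proved in Section 3. Section 4 treats high temperatures, and Section 5 proves Theorem 1.3.

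## 2. Proof of Theorem 1.1(a)

We first outline the argument. Fix $\beta\ge\beta_0(M)$, and suppose for a contradiction that $q_n\to0$ and $\Delta_n\to0$ along a subsequence. All limits in this section are taken along it.

The first step shows that spins at different sites asymptotically commute at all real times. This replaces the bounds of Lieb and Robinson [14], which are of no use here because $\sum_k|J_{jk}|$ has order $\sqrt n$. The second step deduces that the empirical autocorrelation behaves like a classical random element $K$ of $\mathcal K$. The third step is a cavity computation, in the sense of [18], which shows that one additional spin is described by $\mathbb P_K$. The last step uses the norm of the matrix $(J_{jk})$ to find a $K$ for which both $\kappa(K)$ and $\Lambda(K)$ are small, contradicting Theorem 1.4.

**Preliminaries.** Write $\|\cdot\|_p$ for the Schatten norms, so that $\|s^a\|_\infty\le1$. For a random matrix $\xi$ put $\|\xi\|^2:=\mathbb E\operatorname{tr}\xi^*\xi$. With $\Omega:=D^{1/2}$ we have $\|A\Omega\|^2=\mathbb E\langle A^*A\rangle$.

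A *list* $\mathcal B$ is a finite set of insertions $(s_j^a,\tau)$ with $\tau\in[0,\beta)$, in which insertions at the same site have different times. If the insertions are $(A_l,\tau_l)$ with $\tau_1\le\dots\le\tau_r$, put
$$\langle\mathcal B\rangle:=\langle A_1(i\tau_1)\cdots A_r(i\tau_r)\rangle=\operatorname{tr}(A_1D^{\theta_1}\cdots A_rD^{\theta_r}).$$
Here the $\beta\theta_l$ are the successive time differences around $\mathbb T$. Hölder's inequality gives $|\langle\mathcal B\rangle|\le1$, and the same bound holds if real numbers are added to the arguments $i\tau_l$. By Duhamel's formula,
$$(2.1)\qquad\frac{\partial\langle\mathcal B\rangle}{\partial J_{jk}}=\sum_a\int_0^\beta\Big(\big\langle\mathcal B\cup\{(s_j^a,\sigma),(s_k^a,\sigma)\}\big\rangle-\langle\mathcal B\rangle\langle s_j^as_k^a\rangle\Big)d\sigma .$$

Let $(Z_l)$ be at most $n$ of the Gaussian variables, and let $F_l$ be smooth, bounded, matrix-valued functions of all of them, with bounded derivatives. Write $\partial_m:=\partial/\partial Z_m$. Gaussian integration by parts (see [16], Section 1.3) gives
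$$\Big\|\sum_l(Z_lF_l-\partial_lF_l)\Big\|^2=\sum_l\|F_l\|^2+\sum_{l,m}\mathbb E\operatorname{tr}\big((\partial_mF_l)^*\partial_lF_m\big).$$
Consequently,
$$(2.2)\qquad\Big\|n^{-1/2}\sum_lZ_lF_l\Big\|\le\max_l\|F_l\|+2\sqrt n\,\max_{l,m}\|\partial_mF_l\| .$$

**Step 1: asymptotic commutativity.** A *letter* is an operator $s_j^a(t)$ with nonrandom $j$, $a$ and real $t$. A *word* is a product of letters.

**LEMMA 2.1.** *Fix $r$ and $T$. Uniformly over sites $j\ne k$, times $t,t'\in[-T,T]$, and words $W$ with at most $r$ letters and times in $[-T,T]$,*
$$\big\|[s_j^a(t),s_k^b(t')]W\Omega\big\|\to0,\qquad\Big\|\tfrac{d}{dt}s_j^a(t)\,W\Omega\Big\|=O(1).$$

*Proof.* Conjugation by $e^{itH}$ is an isometry that fixes $\Omega$. After doubling $T$, we may therefore take $t'=0$. Below, $C$ denotes constants that depend only on $M$, $\beta$ and $T$.

Let $\mathcal V_r$ be the set of random matrices
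$$\psi=W\,D^{\theta_0}U_1D^{\theta_1}\cdots U_pD^{\theta_p}.$$
Here $W$ is a word as in the statement, $p$ is arbitrary, each $U_l$ is a word with all its times equal to zero, and the $\theta_l\ge0$ are nonrandom with sum $1/2$. By Hölder's inequality, $\|\psi\|_2\le1$. For $0\le t\le T$ put
$$\varepsilon_{r,n}(t):=\sup\big\{\|[s_j^a(u),s_k^b]\psi\|:\ j\ne k,\ a,\ b,\ |u|\le t,\ \psi\in\mathcal V_r\big\}\le2 .$$

For a nonrandom $A$ we have
$$\sqrt n\,\frac{\partial A(t)}{\partial Z_{jm}}=-i\int_0^t[(s_j\cdot s_m)(u),A(t)]\,du,$$
and also
$$\sqrt n\,\frac{\partial D^\theta}{\partial Z_{jm}}=\beta\int_0^\theta D^x(s_j\cdot s_m)D^{\theta-x}dx-\beta\theta\langle s_j\cdot s_m\rangle D^\theta .$$
So, for $\psi\in\mathcal V_r$, the matrix $\sqrt n\,\partial\psi/\partial Z_{jm}$ is a sum of two terms. One is an integral of elements of $\mathcal V_{r+2}$ against a nonrandom complex measure of total variation at most $C(r+1)$. The other is $\psi$ times a random scalar bounded by $C$.

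The equation of motion is
$$\frac d{du}s_j^a(u)=n^{-1/2}\sum_{l\ne j}Z_{jl}V_l(u),\qquad V_l:=-i[s_j\cdot s_l,s_j^a],$$
and $V_l$ is a linear combination, with bounded coefficients, of products $s_j^cs_l^{c'}$. Applying (2.2) to $F_l=V_l(t)\psi$ proves the second assertion.

For the first, take $F_l:=[V_l(u),s_k^b]\psi$ with $l\notin\{j,k\}$, and use the identity
$$[A_1\cdots A_p,B]=\sum_vA_1\cdots A_{v-1}[A_v,B]A_{v+1}\cdots A_p.$$
It gives $\|F_l\|\le C\varepsilon_{r+1,n}(|u|)$. Now let $m\notin\{j,k\}$. Differentiating $V_l(u)$ with respect to $Z_{jm}$ adds two letters, at the sites $j$ and $m$, with time between $0$ and $u$. The same identity and the description of $\partial\psi/\partial Z_{jm}$ therefore give
$$\sqrt n\,\|\partial F_l/\partial Z_{jm}\|\le C(r+1)\,\varepsilon_{r+3,n}(|u|).$$
The omitted term $l=k$ of the equation of motion contributes at most $Cn^{-1/2}$. The commutator vanishes at $u=0$, so (2.2) yields
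$$\varepsilon_{r,n}(t)\le Cn^{-1/2}+C(r+1)\int_0^t\varepsilon_{r+3,n}(u)\,du .$$

By Fatou's lemma, $\varepsilon_r:=\limsup_n\varepsilon_{r,n}$ satisfies the same inequality without the first term. Suppose that $\varepsilon_r(t_0)=0$ for all $r$, as is true for $t_0=0$. Iterating $p$ times gives
$$\varepsilon_r(t_0+\delta)\le2\,\frac{(C\delta)^p}{p!}\prod_{v<p}(r+1+3v).$$
The right side tends to zero as $p\to\infty$ if $3C\delta<1$. Finitely many such steps reach $T$. ∎

Letters are contractions. Hence, in any word applied to $\Omega$, adjacent letters at different sites may be interchanged at a cost $o(1)$. Moreover, $W\Omega$ is Lipschitz in the times of $W$, uniformly in $n$.

**Step 2: the law of the autocorrelation.** Call a list *paired* if each site that occurs in it occurs exactly twice. If the insertions at site $j$ are $(s_j^{a_j},\tau_j)$ and $(s_j^{b_j},\tau_j')$, put
$$K(\mathcal B):=\prod_j\delta_{a_jb_j}K(\tau_j-\tau_j').$$
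We give $\mathcal K$ the topology of locally uniform convergence on $(0,\beta)$.

**LEMMA 2.2.** *Let $w_n\in[0,1]$ be functions of the couplings that are invariant under relabeling the sites. Along a further subsequence, there is a finite measure $\pi_0$ on $\mathcal K$ such that, for every paired list $\mathcal B$,*
$$\mathbb E[w_n\langle\mathcal B\rangle]\to\int K(\mathcal B)\,\pi_0(dK).$$

*Proof.* Put $c(t,t'):=(nN)^{-1}\sum_{j,a}s_j^a(t)s_j^a(t')$. Then $c(t,t')^*=c(t',t)$. Also $\|c(t,t')\|_\infty\le1/M$, because $\sum_a(s^a)^2=N/M$.

By Lemma 2.1 and the Arzelà–Ascoli theorem, we may assume that
$$\varphi(f):=\lim_n\mathbb E[w_n\langle f\rangle]$$
exists for every noncommutative polynomial $f$ in the $c(t,t')$, and is continuous in the times. The Gelfand–Naimark–Segal construction for $\varphi$ represents the $c(t,t')$ as operators of norm at most $1/M$, with a cyclic vector $v$. These operators are strongly continuous in the times. They commute, by Lemma 2.1.

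Let $g$ be a Schwartz function for which $\hat g(\omega):=\int g(t)e^{i\omega t}dt$ has compact support. Define $g_\beta$ by $\hat g_\beta=e^{-\beta\omega}\hat g$. Expanding in an eigenbasis of $H$ gives the KMS identity
$$(2.3)\qquad\int g(t)\langle B(t)A\rangle\,dt=\int g_\beta(t)\langle AB(t)\rangle\,dt .$$

Apply (2.3) with $B=f:=c(t,t')$ and $A=f^*$. By Bochner's theorem, $\varphi(f^*f(u))=\int e^{iu\omega}\nu(d\omega)$ for a finite positive measure $\nu$. Since $f^*$ and $f(u)$ commute in the limit, $\nu=e^{-\beta\omega}\nu$. Thus $\nu$ is concentrated at zero, and $f(u)v=fv$. By commutativity and cyclicity, the limiting operator $c(t,t')$ depends only on $t'-t$. We denote it by $c(t'-t)$.

The operators $c[g]:=\int g(t)c(t)\,dt$, $g\in L^1(\mathbb R)$, generate a commutative unital $C^*$-algebra. Let $\Xi$ be its spectrum, and let $\lambda$ be the measure on $\Xi$ defined by $v$. For $\xi\in\Xi$, the functional $g\mapsto c[g](\xi)$ has norm at most $1/M$. It is positive definite, because $\iint\overline{g(t)}g(t')c(t,t')\,dt\,dt'\ge0$ for every $n$. By Bochner's theorem it is integration against
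$$c_\xi(t)=\int e^{it\omega}\mu_\xi(d\omega),$$
where $\mu_\xi$ is a positive measure of mass at most $1/M$. Letting the test functions tend to point masses, we obtain
$$(2.4)\qquad\varphi\Big(\prod_lc(t_l)\Big)=\int\prod_lc_\xi(t_l)\,\lambda(d\xi).$$

Next apply (2.3) with $B=s_j^a$ and $A=fs_j^a$, where $f$ is any polynomial. Average over $j$ and $a$, and move $f$ to the left using Lemma 2.1. This gives
$$\int g(t)\varphi(fc(-t))\,dt=\int g_\beta(t)\varphi(fc(t))\,dt .$$
By commutativity and cyclicity, $c[g(-\,\cdot)]=c[g_\beta]$. Hence $\mu_\xi(-d\omega)=e^{-\beta\omega}\mu_\xi(d\omega)$ for every $\xi$. So $c_\xi$ extends analytically to $0<\operatorname{Im}z<\beta$, is bounded by $1/M$ there, and is continuous up to the boundary. The function
$$K_\xi(\tau):=c_\xi(i\tau)=\int e^{-\tau\omega}\mu_\xi(d\omega)$$
belongs to $\mathcal K$. Let $\pi_0$ be the image of $\lambda$ under $\xi\mapsto K_\xi$.

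Finally, let $\mathcal B$ have insertions $(A_l,\tau_l)$ with $\tau_1\le\dots\le\tau_{2r}$, and put
$$F_n(\zeta):=\mathbb E\big[w_n\langle A_1(\zeta\tau_1)\cdots A_{2r}(\zeta\tau_{2r})\rangle\big].$$
Suppose first that $\zeta$ is real. By exchangeability we may average over the choice of the $r$ sites, and by Lemma 2.1 we may bring together the two letters at each site. This produces a product of time translates of operators $C^{ab}(t)$. Since $\Delta_n\to0$, equicontinuity gives $\|\tilde C^{ab}(t)\Omega\|\to0$ for every $t$. We can move any factor next to $\Omega$, so each factor may be replaced by $\delta_{ab}$ times the corresponding $c$. By (2.4),
$$F_n(\zeta)\to F(\zeta):=\int\prod_j\delta_{a_jb_j}\,c_\xi(\zeta|\tau_j-\tau_j'|)\,\lambda(d\xi).$$

The functions $F_n$ and $F$ are uniformly bounded and continuous on the strip $0\le\operatorname{Im}\zeta\le\beta/(\tau_{2r}-\tau_1)$. They are analytic in its interior, which contains $i$. The subharmonic functions $\log|F_n-F|$ are uniformly bounded above and tend to $-\infty$ on the real axis. They therefore tend to $-\infty$ at $i$, which is the assertion. ∎

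**LEMMA 2.3.** *If some site occurs exactly once in the list $\mathcal B$, then $\langle\mathcal B\rangle\to0$ in $L^2$.*

*Proof.* Let the insertion at that site be $s_j^a$. By cyclicity of the trace, $\langle\mathcal B\rangle=\operatorname{tr}(D^\theta s_j^aY)$ for some $0<\theta\le1/2$ and some $Y$ with $\|Y\|_{1/(1-\theta)}\le1$. Put $R:=n^{-1}\sum_ls_l^a\otimes\overline{s_l^a}$. By exchangeability,
$$\mathbb E|\langle\mathcal B\rangle|^2=\mathbb E\operatorname{tr}\big((D\otimes\bar D)^\theta R\,(Y\otimes\bar Y)\big)+O(1/n).$$
By Hölder's inequality, followed by complex interpolation between $\theta=0$ and $\theta=1/2$, the trace has modulus at most
$$\big\|(D\otimes\bar D)^\theta R\big\|_{1/\theta}\le\big\|(D\otimes\bar D)^{1/2}R\big\|_2^{2\theta}=\Big(n^{-2}\sum_{l,m}|\langle s_l^as_m^a\rangle|^2\Big)^\theta .$$
For $l\ne m$, $SU(M)$ invariance gives $\langle s_l^as_m^a\rangle=\langle s_l\cdot s_m\rangle/N$. The result now follows from $q_n\to0$. ∎

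**Step 3: adding a spin.** Add a site $0$ with new independent couplings $J_{0j}=Z_{0j}/\sqrt n$. The Hamiltonian becomes
$$H_+:=H-s_0\cdot h,\qquad h^a:=\sum_jJ_{0j}s_j^a .$$
Write $\langle\cdot\rangle_+$ for its Gibbs state and $\mathbb E_0$ for expectation over the new couplings. The $n+1$ sites are exchangeable.

Let $\mathcal A$ be a list at site $0$, and let $\mathcal B$ be a list at the sites $1$ and $2$. Write $\operatorname{tr}[\mathcal A]$ for the trace of the time-ordered product of the corresponding $M\times M$ matrices. Put
$$U(\mathcal A,\mathcal B):=\frac{\operatorname{tr}e^{-\beta H_+}}{\operatorname{tr}e^{-\beta H}}\,\langle\mathcal A\cup\mathcal B\rangle_+ .$$
The Dyson expansion gives
$$(2.5)\qquad U(\mathcal A,\mathcal B)=\sum_{k\ge0}\frac1{k!}\int_{\mathbb T^k}\sum_{a_1,\dots,a_k}\operatorname{tr}\big[\mathcal A\cup\{(s^{a_l},\sigma_l)\}_{l\le k}\big]\,Y_k\,d\sigma,$$
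where $Y_k:=\langle\mathcal B\cup\{(h^{a_l},\sigma_l)\}_{l\le k}\rangle$.

By Wick's formula, $\mathbb E_0|Y_k|^2$ is a sum over the $(2k-1)!!$ pairings of the $2k$ fields. Each term is an average, over $k$ sites, of products of two correlators of modulus at most one. So the $k$th term of (2.5) has $L^2$ norm at most $M(N\beta)^k\sqrt{(2k-1)!!}/k!$. These bounds are summable, and we may pass to the limit term by term.

The variance of $Y_k$ under $\mathbb E_0$ is the sum over those pairings that join the two correlators. Apart from a fraction $O(1/n)$ of the choices of sites, each correlator in such a term contains a site exactly once. Lemma 2.3 therefore gives
$$U(\mathcal A,\mathcal B)-\mathbb E_0U(\mathcal A,\mathcal B)\to0\quad\text{in }L^2.$$
The Peierls–Bogoliubov inequality and $\operatorname{tr}s^a=0$ give $U(\varnothing,\varnothing)\ge M$. Also $|U(\mathcal A,\mathcal B)|\le U(\varnothing,\varnothing)$. With $w_n:=1/\mathbb E_0U(\varnothing,\varnothing)\in[0,1]$, it follows that
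$$\langle\mathcal A\cup\mathcal B\rangle_+-w_n\,\mathbb E_0U(\mathcal A,\mathcal B)\to0\quad\text{in }L^2 .$$

Now evaluate $\mathbb E_0Y_k$ by Wick's formula. If site $1$ occurs once in $\mathcal B$, Lemma 2.3 applies. In particular,
$$(2.6)\qquad\langle s_1\cdot s_2\rangle_+\to0\quad\text{in }L^2 .$$
If $\mathcal B$ is paired, Lemma 2.2 applies with the above $w_n$ and gives
$$(2.7)\qquad\mathbb E\langle\mathcal A\cup\mathcal B\rangle_+\to\int z_K(\mathcal A)\,K(\mathcal B)\,\pi_0(dK),$$
where
$$z_K(\mathcal A):=\sum_{m\ge0}\frac1{2^mm!}\int_{\mathbb T^{2m}}\sum_{a_1,\dots,a_m}\operatorname{tr}\big[\mathcal A\cup\{(s^{a_l},x_l),(s^{a_l},y_l)\}_{l\le m}\big]\prod_lK(x_l-y_l)\,dx\,dy .$$

By (1.1), $\sum_as^a\otimes s^a=\sum_{u,v}e_{uv}\otimes e_{vu}-1/M$, where the $e_{uv}$ are the matrix units. The terms $-1/M$ multiply $z_K(\mathcal A)$ by $\exp(-\beta\kappa(K)/(2M))$, whatever $\mathcal A$ is. The other terms identify the matrix index just before $x_l$ with the index just after $y_l$, and vice versa. The trace thus factors over the loops of the chords $\{x_l,y_l\}$.

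A loop with no insertion contributes $M$. A loop with one insertion $s^a$ contributes $0$, and a loop with two contributes $\operatorname{tr}(s^a)^2=1$. Therefore $z_K(\varnothing)>0$ and
$$(2.8)\qquad\frac{z_K(\{(s^a,0),(s^a,\tau)\})}{z_K(\varnothing)}=\frac1M\,\mathbb P_K(0\text{ and }\tau\text{ lie on the same loop}).$$
Taking both lists empty in (2.7) shows that $\pi(dK):=z_K(\varnothing)\pi_0(dK)$ is a probability measure.

**Step 4: bounding the susceptibility.** For $0\le j,k\le n$ put
$$G_{jk}:=\int_0^\beta\big\langle\{(s_j^1,0),(s_k^1,\tau)\}\big\rangle_+\,d\tau .$$
This is a Gram matrix for the Duhamel inner product. It is real and positive semidefinite, and its entries are bounded by $\beta$. By (2.7), (2.8) and exchangeability,
$$(2.9)\qquad\int\kappa\,d\pi=\lim_n\mathbb EG_{11}=\lim_n\mathbb EG_{00}=\frac1M\int\Lambda\,d\pi .$$

Gaussian integration by parts and (2.1) give
$$\frac1{n+1}\sum_{j\ne k}\mathbb E[J_{jk}G_{jk}]=\mathbb E\,\frac{\partial G_{12}}{\partial J_{12}}\ \longrightarrow\ \int\!\!\int_{\mathbb T^2}K(\sigma)K(\tau-\sigma)\,d\sigma\,d\tau\;\pi(dK)=\int\kappa^2d\pi .$$
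Here the first term of (2.1) involves a paired list and is evaluated by (2.7). The second tends to zero by (2.6).

On the other hand, $\sum_{j\ne k}J_{jk}G_{jk}\le\|J\|_\infty\operatorname{tr}G$. The norm $\|J\|_\infty$ of the Wigner matrix $J$ tends to $2$ in $L^1$, by [3] and Gaussian concentration. Hence $\int\kappa^2d\pi\le2\int\kappa\,d\pi$, and so $\int\kappa\,d\pi\le2$.

By (2.9), some $K\in\mathcal K$ satisfies $\kappa(K)+\Lambda(K)/M\le4$. This contradicts Theorem 1.4, and part (a) follows. ∎

## 3. Long loops

We prove Theorem 1.4. The idea is that the loops together wind once around the circle. Over a range of scales where $K$ is small, the loop that carries the winding can seldom take a shortcut, and so it is long.

Suppose that $\kappa(K)\le4$ and $\Lambda:=\Lambda(K)\le4M$. Let $p(x-y)$ be the probability that $x$ and $y$ lie on the same loop, so that $\int_{\mathbb T}p=\Lambda$. The *length* of a chord is that of the shorter arc between its endpoints, and the chord *covers* the points of that arc. Each chord is used for two jumps, one in each direction. Call the chord *separating* if these jumps belong to different loops.

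Adding a chord whose endpoints lie on one loop splits that loop in two, and the new chord is separating. Adding any other chord merges two loops, and the new chord is not separating. Mecke's formula for the Poisson process therefore gives two facts about $\mathbb P_K$:

(i) The separating chords have intensity $MK(x-y)p(x-y)$.

(ii) The first two factorial moment measures of the chords are bounded by those of the Poisson process with intensity $MK$.

**Choice of scales.** Put
$$\eta:=\frac1{100M^2},\qquad\ell_0:=10^9M^5,\qquad\ell_{k+1}:=\ell_k^5,\qquad k_0:=800M^2.$$
Then $\ell_{k_0}\le\beta/2$. The function $K$ is nonincreasing on $(0,\beta/2]$, so $\tau K(\tau)>\eta$ implies $\int_{\tau/2}^\tau K>\eta/2$. Suppose that this happened for some $\tau\in[\ell_k,\ell_{k+1}]$ for every even $k<k_0$. The intervals $[\tau/2,\tau]$ would be disjoint, and we would get $\int_0^{\beta/2}K>k_0\eta/4=2$, contrary to $\kappa(K)\le4$.

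Hence there are $\ell\ge\ell_0$ and $L=\ell^5\le\beta/2$ such that
$$(3.1)\qquad\tau K(\tau)\le\eta\qquad\text{for }\ell\le\tau\le L .$$
Put $\delta:=1/(1000M^2\ell)$, and fix an arc $I$ of length $L$.

**A likely event.** By (i) and (3.1), the expected number of endpoints in $I$ of separating chords longer than $L$ is at most
$$LMK(L)\Lambda\le4M^2\eta=0.04 .$$

Call a point *bad* if it is covered by a separating chord with length in $(\ell,L]$, or if it lies within distance $\ell$ of a gap shorter than $\delta$. For a given point, the first event has probability at most
$$\int_\ell^L\tau MK(\tau)p(\tau)\,d\tau\le M\eta\Lambda/2\le0.02 .$$
By (ii), the expected number of gaps shorter than $\delta$, per unit length, is at most $\big((4M)^2+1\big)\delta\le17M^2\delta$. The two terms count gaps bounded by two different chords and by a single chord. So the second event has probability at most $3\ell\cdot17M^2\delta=0.051$.

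By Markov's inequality, with probability at least $0.8$ both of the following hold: no separating chord longer than $L$ has an endpoint in $I$, and at least half of $I$ is not bad. We work on this event.

**The winding.** For each loop $\gamma$, define an integer-valued function on $\mathbb T$ by
$$f_\gamma:=\mathbf 1_\gamma+\sum_{x\to y}\pm\mathbf 1_{\operatorname{arc}(x,y)} .$$
The sum runs over the jumps $x\to y$ that $\gamma$ makes along separating chords of length at most $L$, and $\operatorname{arc}(x,y)$ is the covered arc. The sign is $+$ if this arc runs from $x$ to $y$ in the positive direction, and $-$ otherwise.

The function $\mathbf 1_\gamma$ is discontinuous only at endpoints of separating chords. For each jump $x\to y$ of $\gamma$ along such a chord, it falls by one at $x$ and rises by one at $y$. The corresponding term of the sum cancels both discontinuities. So $f_\gamma$ can change only at endpoints of separating chords longer than $L$, and it is almost everywhere constant on $I$.

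The two jumps along a chord contribute opposite terms, so $\sum_\gamma f_\gamma=1$. Hence some loop $\gamma$ has $f_\gamma\ne0$ almost everywhere on $I$.

Almost every point $x\in I$ that is not bad therefore lies on $\gamma$, or is covered by a chord of length at most $\ell$ along which $\gamma$ jumps. In either case $x$ is within distance $\ell$ of a gap of $\gamma$. That gap has length at least $\delta$, so
$$|\gamma\cap[x-2\ell,x+2\ell]|\ge\delta .$$
Let $I^+$ be the $2\ell$-neighborhood of $I$, which has length at most $2L$. Integrating over $x$ gives $|\gamma\cap I^+|\ge\delta L/(8\ell)$.

It follows that
$$2L\Lambda\ge\int_{I^+}\!\int_{I^+}p(x-y)\,dx\,dy\ge0.8\Big(\frac{\delta L}{8\ell}\Big)^2 .$$
Thus $\Lambda\ge\ell/(1.6\cdot10^8M^4)>4M$, a contradiction. ∎

## 4. High temperature

We prove Theorem 1.1(b) by showing that all correlations between different sites vanish. Throughout this section $C$ depends only on $M$.

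Consider the models with couplings $u_ju_kJ_{jk}$, where $u\in[0,1]^n$. For a list $\mathcal B$ and a site $j$, let $\mathcal B_j$ be the part of $\mathcal B$ at site $j$ and let $\mathcal B'$ be the rest. Put
$$\Phi:=\langle\mathcal B\rangle-\langle\mathcal B_j\rangle\langle\mathcal B'\rangle .$$
Let $b_{r,n}\le2$ be the supremum of the $L^2$ norm of $\Phi$ over all $u$, all $j$, and all lists with at most $r$ insertions.

If $u_j=0$, then $\Phi=0$. Moreover,
$$\frac{\partial\Phi}{\partial u_j}=n^{-1/2}\sum_{l\ne j}Z_{jl}u_l\,\partial_l\Phi,$$
where $\partial_l$ now denotes differentiation with respect to the coupling between $j$ and $l$. The sites $l$ that occur in $\mathcal B$ contribute $O(n^{-1/2})$ for fixed $r$.

Let $l$ and $m$ be other sites. By (2.1), $\partial_l\Phi$ and $\partial_m\partial_l\Phi$ are time integrals of sums of boundedly many products of correlators. Each product contains exactly one correlator of the form $\langle\mathcal B'\cup\mathcal W\rangle$, where $\mathcal W$ is supported on $\{j,l,m\}$. Splitting off these sites one at a time, we may replace this correlator by $\langle\mathcal B'\rangle\langle\mathcal W\rangle$ with an $L^2$ error of at most $6b_{r+4,n}$.

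After this replacement we are left with $\langle\mathcal B'\rangle$ times the same derivative computed with $\mathcal B'$ empty. That derivative is zero, since $\Phi$ then vanishes identically. Therefore
$$\|\partial_l\Phi\|\le C\beta\,b_{r+4,n},\qquad\|\partial_m\partial_l\Phi\|\le C\beta^2b_{r+4,n}.$$
Applying (2.2) and integrating over $u_j$, we get
$$\limsup_nb_{r,n}\le C(\beta+\beta^2)\limsup_nb_{r+4,n}.$$
If $C(\beta+\beta^2)<1$, iteration shows that $b_{r,n}\to0$ for every $r$. Since $\langle s_1^a\rangle=0$ by $SU(M)$ invariance, $q_n\to0$.

To treat $\Delta_n$, consider the functions
$$\mathbb E\Big[\big\langle s_1^a(z_1)s_1^b(z_2)s_2^{a'}(z_3)s_2^{b'}(z_4)\big\rangle-\big\langle s_1^a(z_1)s_1^b(z_2)\big\rangle\big\langle s_2^{a'}(z_3)s_2^{b'}(z_4)\big\rangle\Big].$$
They are uniformly bounded and analytic on the tube $\operatorname{Im}z_1<\dots<\operatorname{Im}z_4<\operatorname{Im}z_1+\beta$, and they tend to zero at its purely imaginary points. By Vitali's theorem they tend to zero throughout the tube.

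Their boundary values on $\mathbb R^4$ are equicontinuous by Lemma 2.1, whose proof used no assumption on $q_n$ or $\Delta_n$. The Poisson formula on complex lines shows that every limit of these boundary values is zero.

Write $\tilde C^{ab}(t)=n^{-1}\sum_jQ_j$, where $Q_j$ involves only the letters at site $j$. We obtain
$$\|\tilde C^{ab}(t)\Omega\|^2=\mathbb E\big[\langle Q_1^*\rangle\langle Q_2\rangle\big]+o(1).$$
By $SU(M)$ invariance and Schur's lemma, $\langle Q_2\rangle=0$. Dominated convergence gives $\Delta_n\to0$. ∎

## 5. Generic two-body interactions

We prove Theorem 1.3. The law of $H'$ is invariant under conjugation by a unitary matrix acting on a single site. Averaging over such conjugations at site $2$ gives $\mathbb E\langle Q_1^*Q_2\rangle=0$, in the notation of Section 4. Hence $\Delta_n=O(1/n)$ at every temperature.

Suppose that $\beta\ge\beta_0(M)$ and that $q_n'\to0$ along a subsequence. The four steps of Section 2 apply with the following changes.

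In Lemma 2.1, we use (2.2) separately for each pair of components of the couplings. Lemma 2.2 is unchanged. Lemma 2.3 uses $q_n'\to0$ in place of $q_n\to0$.

In Step 3 the field is $h^a=\sum_{j,b}J_{0j}^{ab}s_j^b$. A Wick contraction of $h^a$ with $h^{a'}$ gives $\delta_{aa'}$ times an average, over $j$ and $b$, of two insertions of $s_j^b$. So (2.7) and (2.8) hold as before, and (2.6) holds for each $\langle s_1^as_2^b\rangle_+$.

In Step 4, use the Duhamel Gram matrix $G_{jk}^{ab}$ of all the $s_j^a$. The matrix $(J_{jk}^{ab})$ is a Wigner matrix of size $(n+1)N$ with its diagonal $N\times N$ blocks removed, so its norm again tends to $2$. Equation (2.9) holds for each component, and
$$\frac1{(n+1)N}\sum_{j\ne k}\sum_{a,b}\mathbb E[J_{jk}^{ab}G_{jk}^{ab}]=\frac1{N^2}\sum_{a,b}\mathbb E\,\frac{\partial G_{12}^{ab}}{\partial J_{12}^{ab}}\to\int\kappa^2d\pi .$$
We reach the same contradiction with Theorem 1.4.

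For small $\beta$, the proof that $b_{r,n}\to0$ in Section 4 applies, again using (2.2) for each pair of components. Put $m_n:=\sum_a\mathbb E[\langle s_1^a\rangle^2]$. By the invariance above, $\langle s_1^a\rangle$ has mean zero conditionally on the couplings that do not involve site $1$. By factorization, its derivative with respect to $J_{12}^{bc}$ has modulus at most $2\beta|\langle s_2^c\rangle|$, up to an error that tends to zero in $L^2$.

The Gaussian Poincaré inequality now gives $m_n\le C\beta^2m_n+o(1)$, with $C$ depending only on $M$. So $m_n\to0$ for small $\beta$, and factorization gives $q_n'\to0$. ∎
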